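\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathrsfs,xspace}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Zb}{\mathbf{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\Rs}{\mathscr{R}}
\newcommand{\triv}{\{1\}}
\newcommand{\inv}{^{-1}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CC}{C}
\DeclareMathOperator{\QZ}{QZ}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\E}{E}

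\title{Embedding locally compact groups in simple groups\\ with trivial centralizer lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Ss$ be the class of compactly generated, topologically simple, non-discrete, totally disconnected locally compact (\tdlc) groups. The members of $\Ss$ with non-trivial centralizer lattice are plentiful and have a well developed theory. Few members with trivial centralizer lattice are known, and those few are locally pro-$p$. We prove that this second part of $\Ss$ is universal: modulo an arbitrarily small compact normal subgroup, every compactly generated \tdlc group is a closed subgroup of an abstractly simple group in $\Ss$ with trivial centralizer lattice. We also determine the full formations $\Cc$ for which the free pro-$\Cc$ group of countably infinite rank is open in a group in $\Ss$. As a consequence, there are simple closed cocompact automorphism groups of locally finite trees that are not locally prosolvable, although no non-trivial element fixes a half-tree.
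\end{abstract}

\tableofcontents

\section{Introduction}

\begin{flushright}
\begin{minipage}[t]{0.6\linewidth}\itshape\small
\dots the essence of mathematics lies precisely in its freedom.

\hfill\upshape (Georg Cantor, \emph{Grundlagen}, 1883)
\end{minipage}
\end{flushright}

\medskip

A subgroup of a totally disconnected locally compact (\tdlc) group is \textit{locally normal} if it has an open normalizer. Caprace, Reid, and Willis \cite{CRW2} used these subgroups to divide up the class $\Ss$ of compactly generated, topologically simple, non-discrete \tdlc groups. The main dividing line is the following. A group $G\in\Ss$ has \textit{trivial centralizer lattice} if each of its non-trivial locally normal subgroups has trivial centralizer. Otherwise $G$ is \textit{micro-supported}: it acts on a compact zero-dimensional space in such a way that every non-empty open set supports a non-trivial element.

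On the micro-supported side there are strong structure theorems \cite{CRW2} and flexible constructions \cite{BuMo,Smith,GaRe}. There are even continuum many local isomorphism classes \cite{Cas}. The other side contains the simple algebraic groups over local fields, and little else is known about it. Caprace and Monod \cite[Problem~5.6]{CM} pose the problem of finding new examples there.

The prime numbers appear to distinguish the two sides. As far as we know, every group in $\Ss$ previously shown to have trivial centralizer lattice is locally pro-$p$ for some prime $p$. Two theorems suggest that this could be forced. The Thompson--Wielandt theorem produces $p$-groups from discrete locally primitive actions on trees (see \cite[\S2.1]{BuMo}). In the non-discrete case, Reid \cite[Corollary~1.4]{Reid} proves that a closed boundary-$2$-transitive automorphism group of a thick locally finite tree is locally prosolvable or micro-supported.

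The matter is closely related to the work of Caprace, Reid, and Wesolek \cite{CRWe}. They approximate each $G\in\Ss$ by dense locally pro-$p$ subgroups $G_{(p)}$, and they embed the centralizer lattice of $G$ in that of $G_{(p)}$. If every group in $\Ss$ were locally pro-$p$ or micro-supported, such approximations would be needed only for the micro-supported groups. This brings us to the subject of the present article: \textit{What does a trivial centralizer lattice imply about the subgroups of a simple group?}

\subsection{An embedding theorem}

For closed subgroups, it implies nothing at all. As in \cite{CRWe}, a \tdlc group is \textit{expansive} if some compact open subgroup has trivial normal core. Every group in $\Ss$ is expansive, and every \tdlc group has arbitrarily small compact normal subgroups with expansive quotient.

\begin{thm}[See Theorem~\ref{thm:embedding}]\label{intro:embedding}
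Every compactly generated expansive \tdlc group is a closed subgroup of an abstractly simple group in $\Ss$ with trivial centralizer lattice.
\end{thm}

If we start with $H\in\Ss$, the ambient group has an \textit{open} subgroup $K\rtimes H$ with $K$ compact. Obstructions found among micro-supported groups can therefore be transported to the other side of $\Ss$. Here is one instance.

\begin{cor}[Corollary~\ref{cor:lattice}]
Some group in $\Ss$ with trivial centralizer lattice has no discrete subgroup of finite covolume.
\end{cor}

\subsection{Simple groups acting on trees}

Theorem~\ref{intro:embedding} already gives groups in $\Ss$ that are neither locally pro-$p$ nor micro-supported. Such groups can be found acting on trees, with a local structure that is known exactly. By a \textit{full formation} we mean a class of finite groups that is closed under subgroups, quotients, and extensions and contains a non-trivial group.

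\begin{thm}[See Theorem~\ref{thm:tree}]\label{intro:tree}
Let $\Cc$ be a full formation and let $F_\omega$ be the free pro-$\Cc$ group of countably infinite rank. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item The class $\Cc$ contains only finitely many simple groups, up to isomorphism.
\item Some group in $\Ss$ has an open subgroup isomorphic to $F_\omega$.
\item There are a locally finite tree $\Tc$ and an abstractly simple, closed, cocompact subgroup $G\le\Aut(\Tc)$ such that $G$ has an open subgroup isomorphic to $F_\omega$ and no non-trivial element of $G$ fixes a half-tree pointwise.
\end{enumerate}
\end{thm}

If $\Alt(5)\in\Cc$, the group $G$ is not locally prosolvable. Boundary-$2$-transitivity in Reid's theorem thus cannot be weakened to cocompactness, even for simple groups. Moreover, approximating $G$ in the sense of \cite{CRWe} never produces a micro-supported group.

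\begin{cor}[Corollary~\ref{cor:dense}]
Let $G$ be as in Theorem~\ref{intro:tree}(ii). In every non-discrete dense locally compact subgroup of $G$, all non-trivial locally normal subgroups have trivial centralizer.
\end{cor}

\subsection{Earlier work and method}

The closest earlier work is that of Barnea, Ershov, Le Boudec, Reid, Vannacci, and Weigel \cite{BELRVW}. They obtain simple groups from the automorphism groups of finite index subgroups of a free group of finite rank. Their examples in $\Ss$ have a quotient of a free pro-$p$ group as an open subgroup. We take from them the idea of playing the automorphisms of a free group against those of an open subgroup.

We work in infinite rank, with free products $U=A\amalg F_\omega$, where $A$ is a compact open subgroup of the group $H$ to be embedded. The group $H$ acts on the kernel $K$ of the retraction $U\to A$. We show that $H$, together with finitely many automorphisms of $U$, generates enough symmetry to make any two epimorphisms from $K$ onto a given finite group equivalent. One further automorphism, defined only on an open subgroup, then rules out all invariant closed subgroups between $\triv$ and $K$. Finally, the Baire category theorem lets us assemble these pieces into an amalgam with trivial quasi-center.

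Several ingredients are classical. The transitivity of $\Aut(F_\omega)$ on epimorphisms goes back to Iwasawa \cite{Iwasawa}. The commutator in Proposition~\ref{prop:homogeneous} is modeled on the Steinberg relations. Generic highly transitive groups were introduced by Dixon \cite{Dixon}. The wreath product in Lemma~\ref{lem:reduction} comes from \cite[Lemma~3.3]{Cas}. Combined with Smith's box product \cite{Smith}, that lemma gives embeddings into micro-supported simple groups, so the content of Theorem~\ref{intro:embedding} is the triviality of the centralizer lattice.

\begin{rmk}
The compact open subgroups of our groups are not topologically finitely generated. In particular, we do not address free pro-$p$ groups of finite rank \cite[Question~1]{BELRVW}, and we obtain no new groups whose compact open subgroups are just infinite. Nor do we decide whether every group in $\Ss$ has a non-trivial contraction group, a question asked in \cite{CRW2}.
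\end{rmk}

\subsection{Structure of article}

Section~2 sets up free products and describes their locally normal subgroups. Section~3 is the core of the article and concerns invariant subgroups. In Section~4 we construct the simple groups. Section~5 derives the results stated above.

\section{Preliminaries}

Homomorphisms of topological groups are continuous. We write $[g,h]:=ghg\inv h\inv$ and ${}^gh:=ghg\inv$. The \textit{support} of a map into a group is the set where its value is not $1$. The \textit{quasi-center} $\QZ(G)$ consists of the elements of $G$ whose centralizer is open. For finite groups $Q$ and $B$, the group $Q\wr B=Q^B\rtimes B$ is the regular wreath product.

\subsection{Admissible classes}

\begin{defn}
A full formation is \textit{admissible} if it contains only finitely many simple groups, up to isomorphism.
\end{defn}

\begin{lem}\label{lem:admissible}
Let $H$ be a compactly generated \tdlc group and $A\le H$ a compact open subgroup with trivial normal core. Then $H$ is second countable, and $A$ is pro-$\Cc$ for some admissible class $\Cc$.
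\end{lem}

\begin{proof}
The group $H$ acts faithfully on a Cayley--Abels graph with vertex set $H/A$. This graph is connected and has finite valency $d$, so $H/A$ is countable. Let $A_n$ be the pointwise stabilizer of the ball of radius $n$ around the vertex $A$. The groups $A_n$ are open and normal in $A_0=A$ and intersect trivially. Each $A_n/A_{n+1}$ embeds in a direct power of $\Sym(d)$. We may thus take for $\Cc$ the class of finite groups whose composition factors are sections of $\Sym(d+2)$.
\end{proof}

Until the end of Section~4, we fix an admissible class $\Cc$ and a second countable pro-$\Cc$ group $A$, which may be trivial.

\subsection{Free groups and bases}

Our reference for this subsection is \cite[\S3.3 and \S9.1]{RZ}. Given a totally disconnected locally compact space $Y$, let $F(Y)$ be the free pro-$\Cc$ group on the pointed profinite space $(Y\cup\{\infty\},\infty)$. It is topologically generated by $Y$. For $Q\in\Cc$, restriction identifies the homomorphisms $F(Y)\to Q$ with the locally constant, compactly supported maps $Y\to Q$. When $Y$ is discrete and countably infinite, $F(Y)$ is the group $F_\omega$.

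Let $U$ be a pro-$\Cc$ group with a closed subgroup $A'$. A subset $X\subseteq U$ is a \textit{basis of $U$ over $A'$} if $U$ is the free pro-$\Cc$ product $A'\amalg F(X)$. Equivalently, for each $Q\in\Cc$, restriction identifies the homomorphisms $U\to Q$ with the pairs consisting of a homomorphism $A'\to Q$ and a finitely supported map $X\to Q$. We use three immediate consequences.
\begin{itemize}
\item An open subgroup of $U$ contains all but finitely many elements of $X$.
\item Distinct elements of $X$ are not conjugate in $U$.
\item A bijection between bases of two groups over $A'$ extends uniquely to an isomorphism that is the identity on $A'$. In particular, $\Sym(X)\le\Aut(U)$.
\end{itemize}

\begin{defn}
Let $L$ be a second countable \tdlc group. Put $Y_L:=L\times\Nb$, and write $y_{g,n}$ for the point $(g,n)$. The sets $L\times\{n\}$ are the \textit{layers} of $Y_L$. We define
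\[
\E(L):=F(Y_L)\rtimes L,\qquad\text{where } {}^h y_{g,n}=y_{hg,n}\text{ for }h\in L.
\]
\end{defn}

A locally constant, compactly supported map on $Y_L$ is invariant under an open subgroup of $L$. The action of $L$ on $F(Y_L)$ is therefore continuous. Thus $\E(L)$ is a second countable \tdlc group, and it is compactly generated if $L$ is.

\begin{lem}\label{lem:basis}
Let $A'\le L$ be a compact open pro-$\Cc$ subgroup, and let $S\ni1$ be a set of representatives for the cosets $A'g$ in $L$. Put $U:=F(Y_L)\rtimes A'$.
\begin{enumerate}[label=(\roman*)]
\item The set $\{y_{s,n}\mid s\in S,\ n\in\Nb\}$ is a basis of $U$ over $A'$.
\item Let $J\neq U$ be a $(U,U)$-double coset in $\E(L)$. Then $S\cap J$ is finite and does not contain $1$. If $g\in J$ and $u$ is $U$-conjugate to $y_{1,n}$, then ${}^gu$ is $U$-conjugate to $y_{s,n}$ for some $s\in S\cap J$.
\end{enumerate}
\end{lem}

\begin{proof}
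The group $U$ is pro-$\Cc$ since $\Cc$ is closed under extensions. A homomorphism $U\to Q$ amounts to a homomorphism $\alpha\colon A'\to Q$ together with a locally constant, compactly supported map $f\colon Y_L\to Q$ such that $f({}^ay)={}^{\alpha(a)}f(y)$. The action of $A'$ on $Y_L$ is free and has compact open orbits. Hence such a map $f$ is determined by its restriction to $S\times\Nb$, which can be any finitely supported map. This proves (i).

For (ii), the compact set $J$ is the disjoint union of the open cosets $Us$ with $s\in S\cap J$. It remains to note that $JU=J$ and ${}^sy_{1,n}=y_{s,n}$.
\end{proof}

\subsection{Locally normal subgroups of free products}

We record a standard computation. Suppose that $q$ and $q'$ lie in the same coordinate subgroup of $Q^B$ and that $g\in Q\wr B$ lies outside $Q^B$. Then ${}^gq$ lies in a different coordinate subgroup, so
\begin{equation}\label{eq:double}
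[q',[q,g]]=[q',q].
\end{equation}

\begin{lem}\label{lem:no_commuting}
Let $U$ have an infinite basis $X$ over $A$. If $N$ is a non-trivial locally normal subgroup of $U$, then $\CC_U(N)=\triv$.
\end{lem}

\begin{proof}
Take $1\neq g\in N$ and $1\neq h\in U$. Choose an epimorphism $\pi\colon U\to B'$ with $B'\in\Cc$ such that $\pi(g)$ and $\pi(h)$ are non-trivial and $W:=\ker\pi$ normalizes $N$. Let $Q\in\Cc$ be non-abelian; a wreath product of two non-trivial groups in $\Cc$ will do.

Define $\tilde\pi\colon U\to Q\wr B'$ to agree with $\pi$ on $A\cup X$, except that finitely many elements of the infinite set $X\cap W$ are sent to generators of $Q^{B'}$. Then $\tilde\pi$ lifts $\pi$, and $\tilde\pi(W)=Q^{B'}$. The group $\tilde\pi(N)$ contains $\tilde\pi(g)$ and is normalized by $Q^{B'}$, so it contains $[Q,Q]^{B'}$ by \eqref{eq:double}. Since $\tilde\pi(h)$ moves the coordinate subgroups, it does not centralize $[Q,Q]^{B'}$. Hence $h\notin\CC_U(N)$.
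\end{proof}

\section{Invariant subgroups of free products}

\subsection{A pair of bases}\label{sec:bases}

Let $U$ have a countably infinite basis $X$ over $A$. For $x\in X$ and $w\in\langle A\cup(X\setminus\{x\})\rangle$, the \textit{elementary automorphism} $\rho_{x,w}$ of $U$ sends $x$ to $xw$ and fixes $A\cup(X\setminus\{x\})$ pointwise. For fixed $x$, the map $w\mapsto\rho_{x,w}$ is a homomorphism.

Choose distinct elements $x_0,x_1,x_2,\dots$ of $X$ such that $X^\circ:=X\setminus\{x_n\mid n\ge0\}$ is infinite. Put $w_1:=x_0$. Since $A$ is second countable, it is topologically generated by a sequence $w_2,w_3,\dots$ that converges to $1$. Define
\[
X':=X^\circ\cup\{x_0\}\cup\{x_nw_n\mid n\ge1\}.
\]
The substitutions $x_n\mapsto x_nw_n$ and $x_n\mapsto x_nw_n\inv$, for $n\geq 1$, define mutually inverse automorphisms of $U$. So $X'$ is a second basis of $U$ over $A$.

\begin{lem}\label{lem:elementary}
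Let $M\le U$ be a closed subgroup. If $M$ is invariant under a highly transitive subgroup of $\Sym(X)$ and under a highly transitive subgroup of $\Sym(X')$, then $M$ is invariant under every elementary automorphism $\rho_{x,w}$.
\end{lem}

\begin{proof}
Let $\Theta$ be the stabilizer of $M$ in $\Aut(U)$. A closed subgroup is determined by its images in finite quotients, which gives the following principle.
\begin{quote}
$(*)$ Let $\gamma\in\Aut(U)$. If for every homomorphism $\pi\colon U\to Q$ with $Q\in\Cc$ there is $\theta\in\Theta$ with $\pi\theta=\pi\gamma$, then $\gamma\in\Theta$.
\end{quote}
For $\gamma\in\Sym(X)$, the map $\pi\gamma$ depends only on the restriction of $\gamma\inv$ to the finite support of $\pi|_X$. By high transitivity and $(*)$, we have $\Sym(X)\le\Theta$. In the same way, $\Sym(X')\le\Theta$.

Take $z\in X^\circ$. Let $\tau\in\Sym(X)$ and $\tau'\in\Sym(X')$ be the transpositions of $x_0$ and $z$. As $\tau'$ fixes $x_1x_0$, it sends $x_1$ to $x_1x_0z\inv$. It agrees with $\tau$ on the rest of $X$. Hence
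\[
\rho_{x_1,\,zx_0\inv}=\tau\tau'\in\Theta.
\]
Any given $\pi$ kills some $z\in X^\circ$, so $(*)$ yields $\rho_{x_1,x_0\inv}\in\Theta$. After inverting and conjugating by $\Sym(X)$, we find that $\rho_{x,x'}\in\Theta$ for all distinct $x,x'\in X$.

Next let $n\ge2$ and $z\in X^\circ$. Let $\tau\in\Sym(X)$ exchange $x_n$ and $z$, and let $\tau'\in\Sym(X')$ exchange $x_nw_n$ and $z$. The product $\theta:=\tau\tau'$ sends $z$ to $zw_n$ and $x_n$ to $x_nw_n\inv$, and it fixes the rest of $X$. Thus $\theta\rho_{x_0,z}\theta\inv=\rho_{x_0,zw_n}$, and it follows that $\rho_{x_0,w_n}\in\Theta$. The elements $w_n$ with $n\ge2$ generate a dense subgroup of $A$, so $(*)$ gives $\rho_{x_0,a}\in\Theta$ for every $a\in A$. Conjugating by $\Sym(X)$ and taking products completes the proof.
\end{proof}

\subsection{Homogeneous subgroups}

Let $U$ have a countably infinite basis $X$ over $A$. We write $K$ for the closed normal closure of $X$ in $U$, so that $U=K\rtimes A$. Every group in $\Cc$ is a quotient of $K$.

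\begin{defn}
A closed normal subgroup $N$ of $K$ is \textit{homogeneous} if, for each $Q\in\Cc$, all epimorphisms $K\to Q$ map $N$ onto the same subgroup of $Q$. That subgroup is then denoted by $N(Q)$.
\end{defn}

Elementary automorphisms fix $A$ pointwise, so they cannot by themselves make all epimorphisms $K\to Q$ equivalent. The missing symmetry is supplied by an expansive overgroup of $A$.

Let $H$ be a second countable \tdlc group that contains $A$ as a compact open subgroup. We take $U:=F(Y_H)\rtimes A\le\E(H)$, with the basis $X$ from Lemma~\ref{lem:basis}. Then $K=F(Y_H)$, and $Y_H$ is the set of $A$-conjugates of elements of $X$.

\begin{prop}\label{prop:homogeneous}
Suppose that $A$ has trivial normal core in $H$. Let $N\le K$ be a closed normal subgroup of $\E(H)$. If $N$ is invariant under every elementary automorphism of $U$ that preserves $K$, then $N$ is homogeneous.
\end{prop}

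\begin{proof}
Let $\Theta$ be the stabilizer of $N$ in $\Aut(K)$. Given a compact open subgroup $W\le H$ and points $y,z\in Y_H$ in different layers, define $\lambda(W;y,z)\in\Aut(K)$ by
\[
{}^gy\longmapsto {}^gy\cdot{}^gz\qquad(g\in W),
\]
with all other points of $Y_H$ fixed. Its inverse is obtained by replacing $z$ with $z\inv$. Call $W$ \textit{good} if $\lambda(W;y,z)\in\Theta$ for all such $y$ and $z$.

The group $A$ is good. Indeed, choose $a\in A$ with $x:={}^ay\in X$. Then $\lambda(A;y,z)$ is the restriction to $K$ of $\rho_{x,{}^az}$. Conjugates of good subgroups are good, because conjugation by $h\in H$ belongs to $\Theta$ and transforms $\lambda(W;y,z)$ into $\lambda({}^hW;{}^hy,{}^hz)$.

Suppose that $W_1$ and $W_2$ are good. Given $y$ and $z$ in different layers, pick $v$ in a third layer, and put $\lambda_1:=\lambda(W_1;y,v)$ and $\lambda_2:=\lambda(W_2;v,z)$. The automorphism $\lambda_2\lambda_1\lambda_2\inv$ fixes the points of $Y_H$ outside the $W_1$-orbit of $y$. Since $H$ acts freely on $Y_H$, for $g\in W_1$ we have
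\[
\lambda_2\lambda_1\lambda_2\inv({}^gy)=
\begin{cases}
{}^gy\cdot{}^gv\cdot{}^gz&\text{if }g\in W_2,\\
{}^gy\cdot{}^gv&\text{if }g\notin W_2.
\end{cases}
\]
Consequently,
\[
\lambda_1\inv\lambda_2\lambda_1\lambda_2\inv=\lambda(W_1\cap W_2;y,z),
\]
and $W_1\cap W_2$ is good. All finite intersections of conjugates of $A$ are therefore good. As $A$ is compact with trivial normal core, the good subgroups form a basis of identity neighborhoods in $H$.

Now let $\pi,\pi'\colon K\to Q$ be epimorphisms, viewed as maps on $Y_H$. Choose a good $W$ such that both maps are constant on $W$-orbits. Each of them is supported on finitely many orbits. If $f\colon K\to Q$ is constant on the $W$-orbits in $Y_H$, then so is $f\circ\lambda(W;y,z)^{\pm1}$. The latter differs from $f$ only on the orbit of $y$, where its value is $f(y)f(z)^{\pm1}$. We call this change a \textit{move}.

Fix a layer $Y_0$ on which both $\pi$ and $\pi'$ are trivial. By shrinking $W$, we may suppose that $Y_0$ contains at least $|Q|$ orbits, unless $H$ is finite. If $H$ is finite, we let $Y_0$ instead be a union of $|Q|$ layers on which $\pi$ and $\pi'$ are trivial. We pass from $\pi$ to $\pi'$ in three stages.
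\begin{enumerate}[label=(\arabic*)]
\item The values of $\pi$ outside $Y_0$ generate $Q$. Use moves with $y\in Y_0$ and $z\notin Y_0$ to make every element of $Q$ occur as a value on $Y_0$.
\item Use moves with $y\notin Y_0$ and $z\in Y_0$ to make the values outside $Y_0$ equal to those of $\pi'$.
\item The values of $\pi'$ generate $Q$. Use moves with $y\in Y_0$ and $z\notin Y_0$ to make all values on $Y_0$ trivial again.
\end{enumerate}
Each stage takes finitely many moves. Hence $\pi'=\pi\theta$ for some $\theta\in\Theta$, and $\pi'(N)=\pi(N)$.
\end{proof}

\subsection{An auxiliary group}\label{sec:R}

There are many homogeneous subgroups, such as the closed derived subgroup of $K$. We now build an overgroup of $U$ that is incompatible with all of the proper non-trivial ones.

Let $B\in\Cc$ be the direct product of one copy of each simple group in $\Cc$. This is the only place in the construction where admissibility is used. Choose a finite set $T$ and an epimorphism $F(T)\to B$. Put $A_0:=A\amalg F(T)$, and let $\beta\colon A_0\to B$ be the extension of this epimorphism that kills $A$.

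Let $D$ be the abstract free product $\Alt(5)^B*\Alt(5)^B$, with the discrete topology. The group $B$ acts on $D$ by permuting the coordinates of each free factor, and $A_0$ acts on $D$ through $\beta$. Define
\[
L:=D\rtimes A_0,\qquad R:=\E(L),\qquad U:=F(Y_L)\rtimes A_0.
\]
The group $R$ is compactly generated. By Lemma~\ref{lem:basis} with $S=D$, the set
\[
X:=T\sqcup\{y_{e,n}\mid e\in D,\ n\in\Nb\}
\]
is a basis of $U$ over $A$. Its closed normal closure $K$ contains $F(Y_L)$. Extend $\beta$ to $U$ by making it trivial on $F(Y_L)$, and let $V\le U$ be the kernel.

Finally, let $\Gamma\le D$ be the free product of the two diagonal copies of $\Alt(5)$, and let $d$ be a non-trivial element of a single coordinate subgroup of the first free factor. The stabilizer of $d$ in $B$ is trivial.

\begin{lem}\label{lem:R}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item The group $D$ centralizes $A_0\cap V$, and both $V$ and $K\cap V$ are normal in $R$.
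\item We have $R=P*_UP'$, where $P$ and $P'$ are profinite groups containing $U$ as an open subgroup of index $60^{|B|}$. The conjugates of $U$ generate $R$.
\item The infinite group $\Gamma$ normalizes $U$ and acts on it by elements of $\Sym(X)$. It fixes $T$ pointwise and acts freely on $X\setminus T$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $A_0\cap V$ is the kernel of $\beta$ on $A_0$, so it acts trivially on $D$. The groups $V$ and $K\cap V$ are normal in $U$, and each is the product of $F(Y_L)$ with a subgroup of $A_0\cap V$. Since $R=DU$, this proves (i).

The quotient $R/V=D\rtimes B$ is the amalgam of two copies of $\Alt(5)\wr B$ over $B=U/V$. Taking preimages gives the splitting in (ii). By \eqref{eq:double}, the normal closure of $B$ in $\Alt(5)\wr B$ is the whole group, which gives the rest of (ii).

For (iii), observe that $\Gamma$ centralizes $A_0$ and that ${}^\gamma y_{e,n}=y_{\gamma e,n}$ for $\gamma\in\Gamma$.
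\end{proof}

\begin{prop}\label{prop:dichotomy}
Let $M$ be a closed normal subgroup of $R$. If $N:=M\cap K$ is homogeneous, then $N=\triv$ or $N=K$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:R}(i), the group $N\cap V$ is normal in $R$. Given $Q_1\le Q\in\Cc$, say that a homomorphism $\pi\colon U\to Q$ is \textit{adapted to $Q_1$} if
\[
\pi(A)=\triv,\qquad \pi(V)=\{\pi(y_{1,n})\mid n\in\Nb\}=Q_1,\qquad \pi(y_{e,n})=1\ \text{ for }e\in D\setminus\triv.
\]
The last condition implies that $\pi(y_{g,n})=1$ for all $g\in L\setminus A_0$.

\medskip\noindent\textit{Claim.} If $\pi$ is adapted to $Q_1$, then
\[
\pi(N\cap V)=\triv\iff N(Q_1\wr B)\cap Q_1^B=\triv.
\]

To prove the claim, define $\varphi\colon V\to Q_1$ by $\varphi(v):=\pi(d\inv vd)$. Choose $t_b\in F(T)$ with $\beta(t_b)=b$ for each $b\in B$. The Kaloujnine--Krasner formula
\[
\Phi(u):=\Bigl(\bigl(\varphi(t_b\inv\, u\,t_{\beta(u)\inv b})\bigr)_{b\in B},\ \beta(u)\Bigr)
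\]
defines a homomorphism $\Phi\colon U\to Q_1\wr B$ with $\Phi\inv(Q_1^B)=V$. For $v\in V$, the $b$-coordinate of $\Phi(v)$ is
\begin{equation}\label{eq:coordinate}
\pi\bigl((t_bd)\inv\, v\,(t_bd)\bigr).
\end{equation}
Since $d$ centralizes $t_b\inv At_b\le A_0\cap V$, it follows that $\Phi(A)=\triv$.

By \eqref{eq:coordinate}, the $b$-coordinate of $\Phi(y_{g,n})$ is trivial unless $g\in t_bdA_0$. The cosets $t_bdA_0=(t_bdt_b\inv)A_0$ are pairwise distinct, because $d$ has trivial stabilizer in $B$. Therefore $\Phi(y_{t_bd,\,n})$ has $b$-coordinate $\pi(y_{1,n})$, and its other coordinates are trivial. So the image of $\Phi$ contains $Q_1^B$, and $\Phi$ is surjective. As $U=KA$, the restriction of $\Phi$ to $K$ is surjective as well. Homogeneity now gives
\[
\Phi(N\cap V)=\Phi(N)\cap Q_1^B=N(Q_1\wr B)\cap Q_1^B.
\]
On the other hand, each $t_bd$ normalizes $N\cap V$. By \eqref{eq:coordinate}, the group $\Phi(N\cap V)$ is thus trivial exactly when $\pi(N\cap V)$ is trivial. The claim follows.

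\medskip

Suppose that $N\neq K$. We first show that for every $Q_1\in\Cc$,
\begin{equation}\label{eq:wreath}
N(Q_1)=\triv\ \Longrightarrow\ N(Q_1\wr B)=\triv.
\end{equation}
Assume that $Q_1$ is non-trivial and $N(Q_1)=\triv$. There is a homomorphism $\pi\colon U\to Q_1$ that is adapted to $Q_1$ and kills $T$. It satisfies $\pi(N)=N(Q_1)=\triv$. By the claim, the normal subgroup $N(Q_1\wr B)$ meets $Q_1^B$ trivially and hence centralizes it. No element outside $Q_1^B$ centralizes $Q_1^B$, so $N(Q_1\wr B)=\triv$.

Because $N\ne K$, some non-trivial $Q_1\in\Cc$ does satisfy $N(Q_1)=\triv$. The group $N(B)$ is the image of $N(Q_1\wr B)$ in $B$, so $N(B)=\triv$. This is the remaining case of \eqref{eq:wreath}. It also shows that $N\le V$.

We now prove by induction on $|Q|$ that $N(Q)=\triv$ for all $Q\in\Cc$. Let $Q$ be non-trivial, and let $Q_1$ be a maximal proper normal subgroup. By the choice of $B$, there is an epimorphism $\sigma\colon B\to Q/Q_1$. Define $\pi\colon U\to Q$ as follows. Send each $t\in T$ to a lift of $\sigma\beta(t)$. Send finitely many of the elements $y_{1,n}$ bijectively onto $Q_1$. Kill $A$ and the rest of $X$.

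The composite of $\pi$ with $Q\to Q/Q_1$ is $\sigma\beta$. Hence $\pi$ is adapted to $Q_1$, and $\pi(K)=Q$. The induction hypothesis and \eqref{eq:wreath} give $N(Q_1\wr B)=\triv$. By the claim,
\[
N(Q)=\pi(N)=\pi(N\cap V)=\triv.
\]
Thus $N$ dies in every finite quotient of $K$, and $N=\triv$.
\end{proof}

\section{Generic amalgams}

\subsection{Definition and basic properties}

Throughout this section, $H$ is a compactly generated \tdlc group that contains $A$ as a compact open subgroup. We assume that the conjugates of $A$ generate $H$ and have trivial intersection. The case $H=A=\triv$ is allowed.

Put $G_0:=\E(H)$. Let $U_0:=F(Y_H)\rtimes A$, and let $X_0$ be its basis over $A$ from Lemma~\ref{lem:basis}. Let $G_1,\dots,G_4$ be copies of the group $R$ from Subsection~\ref{sec:R}. We write $U_i$, $X_i$, $T_i$, and $\Gamma_i$ for the corresponding copies of $U$, $X$, $T$, and $\Gamma$.

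From now on, $U$ denotes a further group with a countably infinite basis $X$ over $A$. The second basis $X'$ and the infinite set $X^\circ\subseteq X\cap X'$ are as in Subsection~\ref{sec:bases}. Let $\Omega$ be the set of tuples $\alpha=(\alpha_0,\dots,\alpha_4)$ of bijections
\[
\alpha_i\colon X_i\to X\quad(i=0,1,2),\qquad \alpha_i\colon X_i\to X'\quad(i=3,4),
\]
such that
\[
\alpha_1(T_1)\cap\alpha_2(T_2)=\varnothing=\alpha_3(T_3)\cap\alpha_4(T_4).
\]
Under pointwise convergence, $\Omega$ is homeomorphic to a non-empty open subset of $\Sym(\Nb)^5$. It is therefore a Baire space.

Each $\alpha_i$ extends to an isomorphism $U_i\to U$ that is the identity on $A$. Identifying the groups $U_i$ with $U$ in this way, we form the abstract amalgamated product
\[
G(\alpha):=G_0*_UG_1*_UG_2*_UG_3*_UG_4.
\]
It has a unique group topology for which every $G_i$ is an open subgroup; see \cite[\S8.B]{CH}. With this topology, $G(\alpha)$ is a non-discrete, compactly generated \tdlc group. The conjugates of $U$ generate it, by Lemma~\ref{lem:R}(ii) and our assumption on $H$.

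By Lemma~\ref{lem:R}(iii), the groups $\Gamma_1$ and $\Gamma_2$ act on $U$ through $\Sym(X)$, while $\Gamma_3$ and $\Gamma_4$ act through $\Sym(X')$.

\subsection{Choosing the identifications}

\begin{lem}\label{lem:transitive}
For a comeager set of $\alpha\in\Omega$, the group $\langle\Gamma_1,\Gamma_2\rangle$ is highly transitive on $X$ and the group $\langle\Gamma_3,\Gamma_4\rangle$ is highly transitive on $X'$.
\end{lem}

\begin{proof}
The two statements have the same proof, so we treat the first. Fix $k$-tuples $\bar x$ and $\bar y$, each consisting of distinct elements of $X$. The set of $\alpha$ for which some word in $\Gamma_1$ and $\Gamma_2$ takes $\bar x$ to $\bar y$ is open, since evaluating a word on $\bar x$ involves only finitely many values of $\alpha_1$ and $\alpha_2$. It suffices to show that this set is dense.

Let $\alpha\in\Omega$, and let $I\subseteq X_2$ be a finite set containing $T_2$. We shall change only $\alpha_2$, and only outside $I$.

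The infinite group $\Gamma_2$ fixes $\alpha_2(T_2)$, which is disjoint from $\alpha_1(T_1)$, and it acts freely on the rest of $X$. Hence there is $\gamma\in\Gamma_2$ such that $\gamma\bar x$ and $\gamma\bar y$ avoid $\alpha_1(T_1)$. Enlarge $I$ so that $\alpha_2(I)$ contains all entries of $\bar x$, $\bar y$, $\gamma\bar x$, and $\gamma\bar y$. Changing $\alpha_2$ outside $I$ then does not affect $\gamma\bar x$ or $\gamma\bar y$.

As $\Gamma_1$ is infinite and acts freely outside $\alpha_1(T_1)$, there are $\gamma',\gamma''\in\Gamma_1$ such that $\gamma'\gamma\bar x$ and $\gamma''\gamma\bar y$ are disjoint from each other and from $\alpha_2(I)$. Similarly, there are a $k$-tuple $\bar z$ of distinct elements of $X_2$ and an element $\delta\in\Gamma_2$ such that $\bar z$ and $\delta\bar z$ are disjoint from each other and from $I$. Redefine $\alpha_2$ outside $I$ so that it sends $\bar z$ to $\gamma'\gamma\bar x$ and $\delta\bar z$ to $\gamma''\gamma\bar y$. The word $(\gamma''\gamma)\inv\delta\gamma'\gamma$ now takes $\bar x$ to $\bar y$.
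\end{proof}

\begin{lem}\label{lem:QZ}
For a comeager set of $\alpha\in\Omega$, the group $G(\alpha)$ has trivial quasi-center.
\end{lem}

\begin{proof}
A \textit{pattern} is a sequence $(J_1,\dots,J_m)$ with $m\ge1$, where $J_k\neq U_{i_k}$ is a double coset of $U_{i_k}$ in $G_{i_k}$ and $i_k\neq i_{k+1}$. There are countably many patterns. For any $\alpha$, each element of $G(\alpha)\setminus U$ lies in $J_m\cdots J_1$ for some pattern.

Fix a pattern and a finite set $I\subseteq X$. We show that the following condition holds on a dense open subset of $\Omega$:
\begin{quote}
$(**)$ Some $x\in X\setminus I$ commutes with no element of $J_m\cdots J_1$.
\end{quote}
Start from a non-empty basic open set. It is specified by finite partial injections $\alpha_0,\dots,\alpha_4$, and we may assume that $\alpha_i$ is defined on $T_i$ for $i\ge1$. We extend these partial maps in finitely many steps. At each moment, an element of $X^\circ$ is \textit{new} if it lies outside $I$, lies outside the ranges of all five partial maps, and has not been selected earlier.

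Select a new element $x$, and put $E_0:=\{x\}$. Suppose that we have defined a finite set $E_{k-1}\subseteq X^\circ$ that is disjoint from the current range of $\alpha_{i_k}$. Let $S$ be the set of coset representatives that was used to define $X_{i_k}$. For each $z\in E_{k-1}$ in turn, choose a layer $n$ on which $\alpha_{i_k}$ is still undefined. Set $\alpha_{i_k}(y_{1,n}):=z$, and let $\alpha_{i_k}$ send the elements $y_{s,n}$ with $s\in S\cap J_k$ to distinct new elements. Let $E_k$ be the set of all new elements selected at this step. If $k<m$, then $E_k$ is disjoint from the current range of $\alpha_{i_{k+1}}$, because $i_{k+1}\neq i_k$. So the process can continue up to $k=m$.

Let $\alpha\in\Omega$ extend the resulting partial maps. By Lemma~\ref{lem:basis}(ii) and induction on $k$, every element of $J_k\cdots J_1$ conjugates $x$ to a $U$-conjugate of an element of $E_k$. We have $x\notin E_m$, and distinct elements of $X$ are not conjugate in $U$. Hence $(**)$ holds for $\alpha$.

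For a comeager set of $\alpha$, condition $(**)$ therefore holds for all patterns and all finite sets $I$. Every open subgroup contains all but finitely many elements of $X$, so for such $\alpha$ we have $\QZ(G(\alpha))\le U$. Lemma~\ref{lem:no_commuting} shows that $\QZ(U)=\triv$.
\end{proof}

\subsection{Simplicity}

The \textit{contraction group} of an element $g$ of a \tdlc group $G$ is
\[
\con(g):=\{u\in G\mid g^nug^{-n}\to1\text{ as }n\to+\infty\}.
\]
We need the following result of Caprace, Reid, and Willis.

\begin{thm}[{\cite[Theorem~1.1]{CRW_Tits}}]\label{thm:Tits_core}
A dense normal subgroup of a \tdlc group $G$ contains $\overline{\con(g)}$ for every $g\in G$.
\end{thm}

\begin{thm}\label{thm:main}
Let $\Cc$ be an admissible class. Let $H$ be a compactly generated \tdlc group, and let $A\le H$ be a compact open pro-$\Cc$ subgroup whose conjugates generate $H$ and have trivial intersection. Then there is an abstractly simple group $G\in\Ss$ with the following properties.
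\begin{enumerate}[label=(\roman*)]
\item Every non-trivial locally normal subgroup of $G$ has trivial centralizer.
\item The group $G$ has an open subgroup $K\rtimes H$, where $K$ is compact and $U:=K\rtimes A$ is isomorphic to $A\amalg F_\omega$.
\item The group $G$ is the amalgamated product over $U$ of $K\rtimes H$ and eight profinite groups, each of which contains $U$ as a proper open subgroup.
\end{enumerate}
\end{thm}

\begin{proof}
The group $H$ is second countable by Lemma~\ref{lem:admissible}, so the constructions above apply. Choose $\alpha\in\Omega$ satisfying the conclusions of Lemmas~\ref{lem:transitive} and~\ref{lem:QZ}, and put $G:=G(\alpha)$. Let $K$ be the closed normal closure of $X$ in $U$. Then $G_0=K\rtimes H$, which gives (ii). Assertion (iii) follows from Lemma~\ref{lem:R}(ii).

\medskip\noindent\textit{Centralizers.}
If a locally normal subgroup of $G$ meets $U$ trivially, then it is discrete. Each of its elements then has an open centralizer, so the subgroup lies in $\QZ(G)=\triv$. Now let $M$ be a non-trivial locally normal subgroup. Then $M\cap U\neq\triv$, and Lemma~\ref{lem:no_commuting} gives $\CC_G(M)\cap U=\triv$. Since $\CC_G(M)$ is locally normal, it is trivial. This proves (i).

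\medskip\noindent\textit{Topological simplicity.}
Let $M$ be a non-trivial closed normal subgroup of $G$. The groups $M\cap U$ and $K$ are non-trivial and normal in $U$. By (i) they do not commute, so $N:=M\cap K$ is non-trivial.

The group $M\cap U$ is normalized by $\Gamma_1,\dots,\Gamma_4$. By Lemma~\ref{lem:elementary}, it is invariant under all elementary automorphisms with respect to the basis $X$. Proposition~\ref{prop:homogeneous}, applied in $G_0$, shows that $N$ is homogeneous. The basis $X_1$ is also identified with $X$, so we may apply Proposition~\ref{prop:dichotomy} to $M\cap G_1$. We conclude that $N=K$.

For $x\in X$ and $a\in A$, both $x$ and $\rho_{x,a}(x)=xa$ now belong to $M$. Hence $U\le M$. The conjugates of $U$ generate $G$, so $M=G$. Thus $G\in\Ss$.

\medskip\noindent\textit{Abstract simplicity.}
Let $M$ be any non-trivial normal subgroup of $G$. It is dense. For $1\le i\le4$, let $F_i\le G_i$ be the copy of the group $F(Y_L)$ from Subsection~\ref{sec:R}, and take $\gamma\in\Gamma_i$ of infinite order. For each $y\in Y_L$, the sequence $\gamma^ny\gamma^{-n}$ leaves every compact subset of $Y_L$, so it converges to $1$. Therefore $F_i\le\overline{\con(\gamma)}$, and Theorem~\ref{thm:Tits_core} gives $F_i\le M$.

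Each $F_i$ is a compact normal subgroup of $U$, so $F_1F_2F_3F_4$ is a closed subgroup of $U$ contained in $M$. The group $F_i$ contains $\alpha_i(X_i\setminus T_i)$. By the disjointness conditions in the definition of $\Omega$, the product contains $X\cup X'$. It then contains every $w_n$, and hence equals $U$. As before, it follows that $M=G$.
\end{proof}

\section{Applications and examples}

\subsection{Closed subgroups of simple groups}

We first remove the requirement that the conjugates of $A$ generate $H$. The overgroup in the next lemma is the one considered in \cite[Lemma~3.3]{Cas}. We include a proof, together with the observation that this overgroup contains a copy of $H$.

\begin{lem}\label{lem:reduction}
Every compactly generated expansive \tdlc group $H$ is a closed subgroup of a compactly generated \tdlc group $H_1$ that has a compact open subgroup whose conjugates generate $H_1$ and have trivial intersection.
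\end{lem}

\begin{proof}
We may assume that $H\neq\triv$. Let $A\le H$ be a compact open subgroup with trivial normal core, and let $\Sigma$ be a finite set with $H=\langle A\cup\Sigma\rangle$. The discrete group $Z:=H/[H,H]A$ is finitely generated and abelian. Write $Z=\Zb^k\oplus Z_0$ with $Z_0$ finite, and put $m:=3|Z_0|$ and $r:=m+k$.

For $i\neq j$, let $\tau_{ij}(h)\in H^r$ have entry $h$ in position $i$, entry $h\inv$ in position $j$, and trivial entries elsewhere. Inside $H^r\rtimes\Sym(r)$, define
\[
A_1:=A^r\rtimes\Sym(r),\qquad H_1:=\langle A_1\cup\{\tau_{12}(s)\mid s\in\Sigma\}\rangle.
\]
The group $H_1$ is open and compactly generated. Modulo the normal closure of $A_1$ in $H_1$, the elements $\tau_{ij}(s)$ for a fixed $s\in\Sigma$ all coincide. They satisfy $\tau_{12}(s)\tau_{23}(s)=\tau_{13}(s)$, so they become trivial. Hence the conjugates of $A_1$ generate $H_1$.

The group $H_1\cap H^r$ projects onto each factor $H$. Consequently $\{h\in H\mid(h,1,\dots,1)\in H_1\}$ is normal in $H$. This subgroup contains $A$. It also contains $[s,s']$ for $s,s'\in\Sigma$, as one sees from $[\tau_{12}(s),\tau_{13}(s')]$. So it contains $[H,H]A$. It follows that $H_1$ contains every tuple in $H^r$ whose entries have sum zero in $Z$.

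Let $N$ be the normal core of $A_1$ in $H_1$. Each projection of $N\cap H^r$ is a normal subgroup of $H$ contained in $A$, so $N\cap H^r=\triv$. Thus $N$ centralizes $H_1\cap H^r$, and in particular every $\tau_{ij}(h)$. The image of $N$ in $\Sym(r)$ therefore preserves every pair $\{i,j\}$. As $r\ge3$, we get $N=\triv$.

Finally, choose $h_1,\dots,h_k\in H$ mapping to the standard basis of $\Zb^k\le Z$, and let $\chi_1,\dots,\chi_k\colon H\to\Zb$ be the coordinate maps. The homomorphism
\[
h\longmapsto\bigl(\underbrace{h,\dots,h}_{m},\ h_1^{-m\chi_1(h)},\dots,h_k^{-m\chi_k(h)}\bigr)
\]
takes values in $H_1\cap H^r$. Projection to the first coordinate is a continuous left inverse, so this homomorphism is a closed embedding.
\end{proof}

\begin{thm}\label{thm:embedding}
Every compactly generated expansive \tdlc group is a closed subgroup of an abstractly simple group $G\in\Ss$ in which all non-trivial locally normal subgroups have trivial centralizer.
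\end{thm}

\begin{proof}
Embed the given group in $H_1$ as in Lemma~\ref{lem:reduction}. Lemma~\ref{lem:admissible} provides an admissible class for which Theorem~\ref{thm:main} applies to $H_1$.
\end{proof}

\begin{cor}\label{cor:lattice}
For every $H\in\Ss$, some $G\in\Ss$ with trivial centralizer lattice has an open subgroup $K\rtimes H$ with $K$ compact. In particular, some group in $\Ss$ with trivial centralizer lattice has no discrete subgroup of finite covolume.
\end{cor}

\begin{proof}
A group $H\in\Ss$ is not compact, so each of its compact open subgroups has trivial normal core and has normal closure $H$. The first assertion thus follows from Lemma~\ref{lem:admissible} and Theorem~\ref{thm:main}.

For the second, take $H$ to be Neretin's group. It belongs to $\Ss$ and has no discrete subgroup of finite covolume \cite{BCGM}. If $G$ had such a subgroup, then so would the open subgroup $K\rtimes H$, and hence so would its quotient by the compact group $K$.
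\end{proof}

\subsection{Free pro-$\Cc$ groups and trees}

\begin{thm}\label{thm:tree}
Let $\Cc$ be a full formation. If some group in $\Ss$ has an open subgroup isomorphic to $F_\omega$, then $\Cc$ is admissible. Conversely, if $\Cc$ is admissible, then there are a locally finite tree $\Tc$ and a closed cocompact subgroup $G\le\Aut(\Tc)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $G$ is abstractly simple, belongs to $\Ss$, and has an open subgroup isomorphic to $F_\omega$;
\item no non-trivial element of $G$ fixes a half-tree pointwise;
\item every group in $\Cc$ is a section of every compact open subgroup of $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $F_\omega$ is open in a group in $\Ss$. By Lemma~\ref{lem:admissible}, it is pro-$\Cc'$ for an admissible class $\Cc'$. Every group in $\Cc$ is a quotient of $F_\omega$, so $\Cc\subseteq\Cc'$, and $\Cc$ is admissible.

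For the converse, apply Theorem~\ref{thm:main} with $H=A=\triv$. We obtain a group $G$ that satisfies (i) and is the amalgam of eight profinite groups $P_1,\dots,P_8$ over the proper open subgroup $U=F(X)$. Regard this amalgam as a star-shaped graph of groups with center $U$, and let $\Tc$ be its Bass--Serre tree. The tree is locally finite, and $G$ acts on it with finitely many orbits and compact open vertex stabilizers. The action is faithful since $G$ is simple and not compact. It therefore identifies $G$ with a closed cocompact subgroup of $\Aut(\Tc)$.

Let $\Tc_1$ and $\Tc_2$ be the half-trees determined by an edge, and let $M$ be the pointwise stabilizer of $\Tc_1$. The stabilizer of the edge normalizes $M$, so $M$ is locally normal. The half-tree $\Tc_1$ contains a vertex $v$ whose stabilizer is conjugate to some $P_j$. This stabilizer is transitive on the neighbors of $v$, of which there are at least two. It thus contains an element $g$ with $g\Tc_2\cap\Tc_2=\varnothing$. The groups $M$ and $gMg\inv$ have disjoint supports, so they commute. Theorem~\ref{thm:main}(i) forces $M=\triv$, which proves (ii).

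Every open subgroup of $G$ contains $F(X\setminus I)\cong F_\omega$ for some finite set $I$. This gives (iii).
\end{proof}

A closed subgroup that acts cocompactly on a locally finite tree is compactly generated, so Theorem~\ref{intro:tree} follows.

\subsection{Passing to dense locally compact subgroups}

A \textit{dense locally compact subgroup} of $G$ is a locally compact group with an injective homomorphism to $G$ whose image is dense. By \cite[Theorem~5.4.1]{CRWe}, if $G\in\Ss$, then every non-discrete dense locally compact subgroup $L$ of $G$ lies in the class $\Rs$ of robustly monolithic \tdlc groups. We use two properties of groups $L\in\Rs$.
\begin{enumerate}[label=(\alph*)]
\item The group $L$ has no non-trivial abelian locally normal subgroup \cite[Proposition~5.1.2]{CRWe}.
\item Every compact open subgroup of $L$ has an infinite pro-$p$-Sylow subgroup $P$ for some prime $p$, and $P$ has infinite intersection with every non-trivial locally normal subgroup of $L$ \cite[Propositions~8.1.2 and~8.2.3]{CRWe}.
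\end{enumerate}

\begin{cor}\label{cor:dense}
Let $G\in\Ss$ have an open subgroup $U\cong F_\omega$, and let $L$ be a non-discrete dense locally compact subgroup of $G$. Then every non-trivial locally normal subgroup of $L$ has trivial centralizer in $L$.
\end{cor}

\begin{proof}
Suppose that $M_1$ is a non-trivial locally normal subgroup of $L$ with $M_2:=\CC_L(M_1)\neq\triv$. We may take $M_1$ to be closed. By (a), we have $M_1\cap M_2=\triv$. Choose a compact open subgroup of $L$ that maps into $U$, and let $P$ be a Sylow subgroup of it as in (b). Then $P$ contains the direct product of the infinite groups $P\cap M_1$ and $P\cap M_2$.

Since $\Cc$ is a full formation, $U$ is a projective profinite group, so its closed pro-$p$ subgroups are free pro-$p$ \cite[\S\S7.6--7.7]{RZ}. In particular, $P$ is torsion-free and so contains $\Zb_p\times\Zb_p$. This group is not free pro-$p$, a contradiction.
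\end{proof}

The actions in Theorem~\ref{thm:tree} are not locally transitive at the vertices stabilized by conjugates of $U$. They leave open a natural case between our examples and Reid's theorem.

\begin{qu}
Let $G\in\Ss$ be a closed, locally primitive group of automorphisms of a locally finite tree. Must $G$ be locally pro-$p$ for some prime $p$, or else micro-supported?
\end{qu}

\end{document}
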